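# Poisson spectral correlations in many-body localized spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spectral signatures of many-body localization, such as the power law in the spectral form factor and the shape of the density of all gaps, are usually derived by modelling the spectrum with Poisson numbers. We derive this model from microscopic Hamiltonians. We give three conditions on the matrix elements of local operators under which consecutive many-body gaps converge jointly to independent exponential variables. The conditions are verified in two settings: (i) with no unproved hypothesis, for the random-field XXZ chain with next-nearest-neighbour exchange, when the disorder grows as a power of the length; and (ii) at fixed strong disorder, for finite-range chains with random couplings, assuming only the limited level attraction bound under which they are known to localize. In both settings the Poisson forms of the gap ratio, the form factor and the density of gaps become exact for long chains, even in a single sample.

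## 1. Introduction

An isolated quantum system with many interacting parts can either thermalize or keep a permanent local memory of its initial state. Energy levels are the most widely used means of telling these behaviours apart. Thermalizing systems show the level repulsion of random matrices, while many-body localized (MBL) systems are expected to have uncorrelated levels [1].

Prasad, Prakash, Pixley and Kulkarni [2], building on Refs. [3, 4], developed this expectation into two long-ranged probes: the spectral form factor (SFF) and the density of all gaps (DOG) of $N$ consecutive levels. They evaluated both for Poisson numbers and found numerical agreement with spin chains of up to 18 sites. The step from the spin chain to the Poisson numbers was an assumption.

That step is hard to justify. A chain of length $L$ has $2^L$ levels but only $O(L)$ random parameters. Moreover, the energies of distant regions add, so the spectrum is not a superposition of independent spectra, as it is in the proofs for the Anderson model [5]. Poisson statistics are known for classical spin systems [6]. The closest quantum result is that of De Roeck and Hannani [7] for the Quantum Sun model, whose couplings decay exponentially with the distance from a fixed bath. For spatially homogeneous chains, localization has been proved on rare disorder configurations [8], under a limited level attraction (LLA) assumption [9, 10, 11], and for chains with very weak links [11]. To our knowledge, Poisson statistics have not been proved for these chains, even assuming LLA.

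Here we supply this step. We perturb the disorder by an amount too small to change its distribution but much larger than the level spacing. In a localized system each level then moves with a nearly constant velocity, and different levels have nearly independent velocities. Repeating this on successively finer scales randomizes the spectrum down to the level spacing.

Section 2 defines the probes and Section 3 states the results. Section 4 proves the general criterion. Section 5 relates it to other work and Section 6 concludes. The appendices treat the individual models.

## 2. Measures of spectral correlations

Let $E_1<\dots<E_D$ be the levels of a chain of length $L$ and let $\delta_n=E_{n+1}-E_n$. We measure gaps in units of the local mean spacing
$$\mu_n=\frac{E_{n+Q}-E_n}{Q},\qquad Q=Q_L\to\infty,\quad Q\le De^{-L^{1/3}}. \tag{1}$$

We say that the chain has **Poisson statistics** if, for every such $Q$, every $k$, every bounded continuous $f$ and all $0\le a<b\le1$,
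$$\frac1{(b-a)D}\sum_{aD<n\le bD}f\Big(\frac{\delta_n}{\mu_n},\dots,\frac{\delta_{n+k-1}}{\mu_n}\Big)\longrightarrow \mathbb E f(e_1,\dots,e_k) \tag{2}$$
in probability as $L\to\infty$. Here the $e_i$ are independent exponential variables of mean one, and the $o(D)$ undefined terms are omitted. Below, $\langle\cdot\rangle$ denotes this average over $n$, with or without a further disorder average.

### 2.1 The adjacent gap ratio

By (2), the ratio $r_n=\min(\delta_n,\delta_{n+1})/\max(\delta_n,\delta_{n+1})$ has limiting density $2/(1+r)^2$. In particular $\langle r\rangle\to2\log2-1$.

### 2.2 The spectral form factor

For fixed $N$, let
$$K(\tau,N)=\Big\langle\Big|\sum_{l=0}^{N-1}e^{i\tau E_{n+l}/\mu_n}\Big|^2\Big\rangle .$$
A sum of $k$ exponential gaps has characteristic function $(1-i\tau)^{-k}$. Hence (2) gives
$$K(\tau,N)\to N+2\,\mathrm{Re}\sum_{k=1}^{N-1}\frac{N-k}{(1-i\tau)^k}=N+\frac2{\tau^2}-\frac{(1+i\tau)^{1-N}+(1-i\tau)^{1-N}}{\tau^2}. \tag{3}$$
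This is the expression of Refs. [2, 3, 4]. It contains the power law $K-N\simeq2/\tau^2$ for $\tau\gg N^{-1/2}$.

### 2.3 The density of all gaps

The DOG is the distribution of $(E_{n+l}-E_{n+l'})/\mu_n$ over $n$ and over distinct $l,l'\in\{0,\dots,N-1\}$. By (2) it converges weakly to the Poisson form of Ref. [2],
$$\chi^P(x,N)=\frac{e^{-|x|}}{N(N-1)}\sum_{k=1}^{N-1}(N-k)\frac{|x|^{k-1}}{(k-1)!}. \tag{4}$$

## 3. Results for physical models

Table 1 lists the models and the hypotheses each one needs.

| Model | Disorder strength | Unproved hypothesis | Result |
|---|---|---|---|
| Diagonal chain, arbitrary interactions | any fixed value | none | Theorem 1 |
| Random-field XXZ chain (7) | $W\ge L^p$ | none | Theorem 2 |
| Random-coupling chain (8) | fixed and strong | LLA | Theorem 3 |
| Floquet chain | any fixed value | (C1)–(C3) | Appendix D |

*Table 1. Models for which we obtain Poisson statistics.*

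### 3.1 A general criterion

Write $X_x,Z_x$ for the Pauli matrices at site $x$, and consider
$$H=H_0+\sum_{i=1}^Mh_iA_i . \tag{5}$$
We make the following standing assumptions, with all bounds uniform in $L$.

- $H_0$ is deterministic and Hermitian, with $\|H_0\|\le CL$.
- The $A_i$ are nonzero, Hermitian and traceless, satisfy $\|A_i\|\le1$, and include $Z_1,\dots,Z_L$. They split into a bounded number $F$ of families, within each of which the supports are disjoint. Thus $L\le M\le FL$.
- The $h_i\in[-1,1]$ are independent and have densities of bounded total variation. Uniform distributions qualify.
- $H$ is restricted to a subspace of dimension $D\ge2^L/(L+1)$ that is invariant under $H_0$ and all $A_i$. Examples are the full space and a conserved zero-magnetization sector.

The spectrum is almost surely simple, because the discriminant is a polynomial in $h$ that is nonzero for large generic fields. For an eigenstate $|\alpha\rangle$, define its *profile* $m^\alpha\in\mathbb R^M$ by $m^\alpha_i=\langle\alpha|A_i|\alpha\rangle$. Define also the weight of very slow transitions,
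$$\Phi(H)=\frac1D\sum_i\ \sum_{0<|E_\alpha-E_\beta|\le\omega}|\langle\alpha|A_i|\beta\rangle|^2,\qquad\omega=e^{-L^{1/5}}. \tag{6}$$

**Theorem 1.** *Let $q>0$ be fixed and $d=d_L\in[e^{-L^{1/5}},1]$. Suppose that*

**(C1)** $\ \mathbb P(\Phi(H)>d^4L^{-10})=o(1/L)$.

*Suppose also that, with probability $1-o(1)$, there is a set $\mathcal S$ of $(1-o(1))D$ eigenstates such that*

**(C2)** $\ |m^\alpha|^2\ge qL$ *for all $\alpha\in\mathcal S$, and*

**(C3)** $\ |m^\alpha-m^\beta|\ge d$ *for all distinct $\alpha,\beta\in\mathcal S$.*

*Then $H$ has Poisson statistics.*

Physically, (C1) says that local observables have stopped relaxing by time $1/\omega$. Condition (C2) says that they retain memory, and (C3) that they distinguish the eigenstates. If the $A_i$ are just the $Z_x$ and $H_0$ is diagonal, all three hold with $q=d=1$.

### 3.2 Spin chain with random fields

The disordered Hamiltonian of Ref. [2], which we take with open ends, is
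$$H=\sum_xw_xS^z_x+\sum_{l=1,2}J_l\sum_x\big(S^x_xS^x_{x+l}+S^y_xS^y_{x+l}+\Delta S^z_xS^z_{x+l}\big), \tag{7}$$
with independent $w_x$ uniform on $[-W,W]$.

**Theorem 2.** *There is a constant $p$ such that, for any fixed $J_1,J_2,\Delta$, even $L$ and $W\ge L^p$, the zero-magnetization sector of (7) has Poisson statistics.*

For $W=L^p$ the exchange terms are still exponentially larger than the level spacing, so the spectrum cannot be replaced by that of the diagonal part. The proof is in Appendix A.

### 3.3 Spin chains at fixed disorder strength

Fix a range $R$. For each interval $I$ with $|I|\le R$, let $W_I$ be a traceless Hermitian operator supported in $I$, with $\|W_I\|\le1$. Consider
$$H=\sum_xh_xZ_x+\sum_{|I|\le R}\gamma^{|I|}\xi_IW_I, \tag{8}$$
with all $h_x,\xi_I$ independent and uniform on $[0,1]$. This is the finite-range case of the model of Ref. [10]. It includes mixed-field Ising and XXZ chains with random bonds.

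Let $H_B$ be the sum of the terms supported in an interval $B$, acting on the spins in $B$. The assumption LLA$(C_0,\nu)$ of Refs. [9, 10] is that, for all $B$ and all $\varepsilon>0$,
$$\mathbb P(\text{two eigenvalues of }H_B\text{ differ by less than }\varepsilon)\le C_0^{|B|}\varepsilon^\nu . \tag{9}$$
This is a crude bound on the smallest gap. It is compatible with both Poisson and random-matrix statistics.

**Theorem 3.** *For all $R,C_0,\nu$ there is $\gamma_1>0$ with the following property. If $0<\gamma<\gamma_1$ is fixed and (9) holds for every $L$, then (8) has Poisson statistics. If the $W_I$ conserve magnetization, the same is true within the zero-magnetization sector. On the full space, $\mu_n$ in (2) can be replaced by $\bar\mu(E_n)$, where*
$$\bar\mu(E)=2^{-L}\sqrt{2\pi v}\;e^{E^2/2v},\qquad v=2^{-L}\,\mathbb E\,\mathrm{Tr}H^2 . \tag{10}$$

The proof is in Appendices B and C.

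## 4. On the origin of Poisson signatures in the MBL phase

This section proves Theorem 1. Throughout, $L$ is large and $C,c>0$ denote constants independent of $L$. We put $\|O\|_2^2=D^{-1}\mathrm{Tr}\,O^\dagger O$ and
$$\epsilon_0=e^{-L^{1/4}},\qquad\epsilon_j=2^{-j}\epsilon_0,\qquad J=2L,\qquad s^2=\sum_{j=0}^J\epsilon_j^2 .$$
With $O(t)=e^{iHt}Oe^{-iHt}$, let $\mathcal A_TO=T^{-1}\int_0^TO(t)\,dt$. Then $\mathcal A_\infty O$ is the diagonal part of $O$ in the eigenbasis.

### 4.1 Perturbing the disorder

**Lemma 1.** *Let $H'=H+\epsilon V$, where $V=\sum_iu_iA_i$, $|u|\le2\sqrt M$ and $0<\epsilon\le\epsilon_0$. Suppose that $H$ and $H'$ both have simple spectrum and $\Phi\le d^4L^{-10}$. Then the eigenstates of $H'$ can be labelled so that*
$$\frac1D\sum_\alpha\Big[\Big(\frac{E'_\alpha-E_\alpha}{\epsilon}-u\cdot m^\alpha\Big)^2+|m'^\alpha-m^\alpha|^2\Big]\le Cd^4L^{-9}. \tag{11}$$

*Proof.* Take $T=\lceil\epsilon_0^{-1/3}\rceil$. Averaging multiplies a matrix element of frequency $\Omega$ by a factor of modulus at most $\min(1,2/|\Omega T|)$. Therefore
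$$\sum_i\|\mathcal A_TA_i-\mathcal A_\infty A_i\|_2^2\le\Phi+\frac{4M}{(\omega T)^2}\le2d^4L^{-10}. \tag{12}$$
The same holds for the averages $\mathcal A'$ defined by $H'$.

Next we make a Schrieffer–Wolff rotation [12]. The anti-Hermitian operator $S=-i\int_0^T(1-t/T)V(t)\,dt$ satisfies $[H,S]=V-\mathcal A_TV$ and $\|S\|\le T\|V\|\le CTL$. With $\mathcal U=e^{\epsilon S}$, Taylor's formula gives
$$\|\mathcal UH'\mathcal U^\dagger-H-\epsilon\mathcal A_TV\|\le C\epsilon^2TL^2 .$$
We also have $\|\mathcal U-1\|\le C\epsilon TL$ and, by Duhamel's formula, $\|\mathcal A'_TA_i-\mathcal A_TA_i\|\le C\epsilon TL$. The factor $\epsilon T$ is smaller than any fixed power of $d/L$. Combining these bounds with (12) and the Cauchy–Schwarz inequality in $i$ gives
$$\epsilon^{-2}\|\mathcal UH'\mathcal U^\dagger-(H+\epsilon\mathcal A_\infty V)\|_2^2+\sum_i\|\mathcal U(\mathcal A'_\infty A_i)\mathcal U^\dagger-\mathcal A_\infty A_i\|_2^2\le Cd^4L^{-9}.$$

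Let $P_{\alpha\beta}=|\langle\alpha|\mathcal U|\beta'\rangle|^2$, where $|\beta'\rangle$ are the eigenstates of $H'$. The left side equals
$$\frac1D\sum_{\alpha,\beta}P_{\alpha\beta}\Big[\Big(\frac{E'_\beta-E_\alpha}{\epsilon}-u\cdot m^\alpha\Big)^2+|m'^\beta-m^\alpha|^2\Big].$$
The matrix $P$ is doubly stochastic, so it is an average of permutation matrices. One of these permutations satisfies (11). This last step is the argument of Hoffman and Wielandt [13]. ∎

Let $u_0,\dots,u_J$ be independent standard Gaussian vectors in $\mathbb R^M$, independent of $h$. Set
$$h^{(0)}=h,\qquad h^{(j+1)}=h^{(j)}+\epsilon_ju_j\quad(j<J).$$
Translating a density by $y$ changes it in $L^1$ by at most $|y|$ times its total variation. So the law of each $h^{(j)}$ is within $CL\epsilon_0$ of the law of $h$ in total variation. It therefore suffices to prove (2) for $H^{(J)}=H(h^{(J)})$.

At each step, carry the eigenstate labels forward by the permutation that minimizes the left side of (11). By (C1) and a union bound, Lemma 1 applies at all $J$ steps with probability $1-o(1)$. On that event, Markov's inequality shows that for all but $CD/L$ labels the bracket in (11), summed over the steps, is at most $d^4L^{-7}$.

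The profile of such a label stays within $\sqrt J\,d^2L^{-7/2}$ of its initial value. From now on $m^\alpha$ denotes that initial value. Since $|u_j|\le C\sqrt L$, these labels satisfy
$$\Big|\frac{E^{(j+1)}_\alpha-E^{(j)}_\alpha}{\epsilon_j}-u_j\cdot m^\alpha\Big|\le d^2L^{-2}\qquad\text{for all }j<J. \tag{13}$$

### 4.2 Surrogate levels

Conditioning on (13) would destroy the independence of the $u_j$. Instead, for every label let $\zeta_j^\alpha$ be the quantity inside the modulus in (13), clipped to the interval $[-d^2L^{-2},d^2L^{-2}]$. Put $\zeta^\alpha_J=0$ and define the *surrogate levels*
$$\tilde E_\alpha=E_\alpha^{(0)}+\sum_{j=0}^J\epsilon_j(u_j\cdot m^\alpha+\zeta_j^\alpha).$$
No clipping occurs when (13) holds, and $\epsilon_J\le4^{-L}$. Hence
$$\mathbb E\,\#\{\alpha:|\tilde E_\alpha-E^{(J)}_\alpha|>3^{-L}\}=o(D). \tag{14}$$

The early errors $\epsilon_j\zeta_j^\alpha$ may be far larger than the level spacing. The next lemma shows that each is smoothed out by the following step. Write $g_\Sigma$ for the centred Gaussian density with covariance $\Sigma$.

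**Lemma 2.** *Fix $k$. Let $v_1,\dots,v_k\in\mathbb R^M$ have Gram matrix $\Gamma\ge b^2>0$. Let $\zeta_j\in\mathbb R^k$ be functions of $u_0,\dots,u_j$ with $\zeta_J=0$ and $|\zeta_j|\le\eta b$, where $0<\eta\le C/L$. Then the vector $\sum_j\epsilon_j\big((u_j\cdot v_l)_{l\le k}+\zeta_j\big)$ has a density $f$ satisfying*
$$e^{-CL\eta}g_{s_-^2\Gamma}\le f\le e^{CL\eta}g_{s_+^2\Gamma},\qquad s_\pm=s\,e^{O(L\eta)} .$$

*Proof.* After multiplying by $\Gamma^{-1/2}$, the increments become $\epsilon_j(G_j+\zeta_j)$, where $G_j$ is a standard Gaussian independent of the past and $|\zeta_j|\le\eta$. Apply the inequality $|x+y|^2\le(1+\eta)|x|^2+(1+\eta^{-1})|y|^2$ in both directions. For a scalar variance $a$ and $|y|\le2\eta\sqrt a$, it gives
$$e^{-C\eta}g_{a/(1+\eta)}(x)\le g_a(x+y)\le e^{C\eta}g_{(1+\eta)a}(x). \tag{15}$$

Let $f_j$ be the density of the sum of increments $j,\dots,J$, conditional on $u_0,\dots,u_{j-1}$. Then $f_J=g_{\epsilon_J^2}$ and
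$$f_j(x)=\mathbb E_{u_j}f_{j+1}(x-\epsilon_jG_j-\epsilon_j\zeta_j).$$
Suppose that $f_{j+1}\le\theta g_a$ for deterministic $\theta$ and $a\ge\epsilon_{j+1}^2$. Since $|\epsilon_j\zeta_j|\le2\eta\sqrt a$, (15) gives $f_j\le\theta e^{C\eta}g_{(1+\eta)a+\epsilon_j^2}$. The lower bound propagates in the same way, with variance $a/(1+\eta)+\epsilon_j^2$. Iterating $J=2L$ times proves the claim. ∎

### 4.3 Correlations of the surrogate levels

Fix $h^{(0)}$ satisfying (C2) and (C3). All labels in this subsection belong to $\mathcal S$, and all estimates are uniform in $h^{(0)}$. We write $\varrho$ for any quantity of size $O(e^{-cL^{0.3}})$. Multiplying it by fixed powers of $L$, $1/d$ or $1/\epsilon_0$ gives another such quantity.

**Few profiles are aligned.** Call distinct labels *aligned* if $|m^\alpha\cdot m^\beta|>L^{2/3}$. For a unit vector $a$, let $O$ be the part of $\sum_ia_iA_i$ belonging to one of the $F$ families. Jensen's inequality, tracelessness and disjointness of supports give
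$$\sum_\beta e^{t\langle\beta|O|\beta\rangle}\le2^L\prod_i\cosh(ta_i)\le2^Le^{t^2/2}.$$
So at most $2F\,2^Le^{-x^2/2F^2}$ labels have $|a\cdot m^\beta|\ge x$. Taking $a=m^\alpha/|m^\alpha|$ and $x=L^{2/3}/\sqrt M$ shows that each label is aligned with at most $D\varrho$ others.

**The mean density.** Define
$$p_\alpha(x)=g_{s^2|m^\alpha|^2}(x-E^{(0)}_\alpha),\qquad\lambda=\sum_{\alpha\in\mathcal S}p_\alpha,\qquad\mathcal G=\{x:\lambda(x)\ge D/L^2\}.$$
We have $\lambda\le CD/\epsilon_0$ and $|\mathcal G|\le L^2$. Since $\|H\|\le CL$, we also have $\int_{\mathcal G}\lambda=(1-o(1))D$.

By (C2), each $p_\alpha$ has width of order $\epsilon_0\sqrt L$. Within $L^{0.15}$ widths of its centre, a shift of at most $2\epsilon_0$ changes it by a factor $1+o(1)$. Further out it has size $\varrho$. Thus
$$\lambda(x+y)=(1+o(1))\lambda(x)\qquad(x\in\mathcal G,\ |y|\le2\epsilon_0). \tag{16}$$

Call a tuple $(\alpha_0,\dots,\alpha_k)$ *generic* if its labels are distinct and no two are aligned. The normalized profiles then have Gram matrix $1+O(L^{-1/3})$. Lemma 2 applies with $\eta=CL^{-5/2}$. Splitting again at $L^{0.15}$ widths, we find that the surrogate levels of a generic tuple have joint density
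$$(1+o(1))\prod_{l=0}^kp_{\alpha_l}(x_l)+\varrho . \tag{17}$$

**Aligned levels rarely meet.** Put $\ell=L^3/D$. Call $\alpha$ *isolated* if no label aligned with it has its surrogate level within $\ell$ of $\tilde E_\alpha$.

**Lemma 3.** *Fix $k\ge0$. The expected number of generic tuples $(\alpha_0,\dots,\alpha_k)$ whose surrogate levels lie within $\ell$ of one another, and whose labels are not all isolated, is at most $D\varrho$.*

*Proof.* We sum over generic tuples, indices $i$, and labels $\beta$ aligned with $\alpha_i$. There are at most $D^{k+2}\varrho$ choices, which we split into two cases.

*Case 1: $m^\beta$ is at distance at least $d^2/L$ from the affine span of the $m^{\alpha_l}$.* Let $v_l=m^{\alpha_l}-m^{\alpha_0}$ for $1\le l\le k$, and $v_{k+1}=m^\beta-m^{\alpha_0}$. For coefficients $b=(b',b_{k+1})$,
$$\Big|\sum_lb_lv_l\Big|\ge\max\Big(\frac{d^2}{L}|b_{k+1}|,\ c\sqrt L\,|b'|-C\sqrt L\,|b_{k+1}|\Big)\ge\frac{cd^2}{L}|b| .$$
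So Lemma 2 applies, with $\eta=C/L$, to the $k+1$ differences from $\tilde E_{\alpha_0}$. The probability that they all have modulus at most $2\ell$ is at most $(C\ell L/\epsilon_0d^2)^{k+1}$. This case contributes $D\varrho$.

*Case 2: the distance is smaller.* Then
$$m^\beta-m^{\alpha_i}=\sum_{l\ne i}b_l(m^{\alpha_l}-m^{\alpha_i})+y,\qquad|y|<d^2/L .$$
By (C3), the left side has length at least $d$. So $k\ge1$, and $|b_l|\ge cd/\sqrt L$ for some $l\ne i$. Solving for $m^{\alpha_l}$ places it within $Cd/\sqrt L<d/8$ of the linear span of $m^\beta$ and the other $k$ profiles.

The ball of radius $\sqrt M$ in this span has a $d/8$-net of at most $(C\sqrt L/d)^{k+1}$ points. By (C3), each net point has at most one profile within distance $d/4$. Once the other labels are chosen, there are thus at most $(C\sqrt L/d)^{k+1}$ possibilities for $\alpha_l$. Case 2 therefore comprises only $D^{k+1}\varrho$ choices. Applying Lemma 2 to the $k$ differences within the tuple bounds the probability of each by $(C\ell/\epsilon_0)^k$. This case also contributes $D\varrho$. ∎

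Taking $k=0$ shows that the expected number of non-isolated labels is $o(D)$.

**Factorial moments.** Choose $\alpha_0\in\mathcal S$ uniformly. If it is isolated and $\tilde E_{\alpha_0}\in\mathcal G$, let
$$\Xi=\{\lambda(\tilde E_{\alpha_0})(\tilde E_\beta-\tilde E_{\alpha_0}):\beta\ne\alpha_0\text{ isolated}\}.$$
Otherwise let $\Xi$ be empty. By Lemma 3 and (17), this happens with probability $o(1)$.

Let $Y$ be a finite union of bounded intervals. Labels contributing to $\Xi(Y)$ are isolated and have surrogate levels within $CL^2/D\ll\ell$ of $\tilde E_{\alpha_0}$. Hence only generic tuples enter the $k$th factorial moment of $\Xi(Y)$. By Lemma 3, dropping the isolation requirement on these tuples changes the moment by $\varrho$.

Non-generic tuples form a fraction $\varrho$ of all tuples, and $p_\alpha\le C/\epsilon_0$. So the sum of (17) over generic tuples is $(1+o(1))\prod_l\lambda(x_l)+D^{k+1}\varrho$. We integrate this over $x_0\in\mathcal G$ and $x_l\in x_0+Y/\lambda(x_0)$, a region of volume at most $L^2(CL^2/D)^k$. By (16), the factorial moment equals
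$$\frac{1+o(1)}{|\mathcal S|}\int_{\mathcal G}\lambda(x_0)\,|Y|^k\,dx_0+\varrho\longrightarrow|Y|^k .$$
Thus $\Xi(Y)$ converges, in law and in its mean, to a Poisson variable of mean $|Y|$. By Kallenberg's criterion [14], convergence of means and void probabilities for all such $Y$ implies that $\Xi$ converges to the Poisson process of unit intensity.

### 4.4 Unfolding the true spectrum

Call a label *exceptional* if it lies outside $\mathcal S$, is not isolated, or is counted in (14). The expected number of exceptional labels is $o(D)$. We must check that their true and surrogate levels rarely fall near a typical level.

Fix $a$, $n_*$ and a point $y$. Consider the isolated labels $\alpha_0$ with $\tilde E_{\alpha_0}\in\mathcal G$ for which
$$\lambda(\tilde E_{\alpha_0})|y-\tilde E_{\alpha_0}|\le a\quad\text{and}\quad\Xi([-3a,3a])\le n_* .$$
By (16), any one of them sees all the others in $[-3a,3a]$, so there are at most $n_*+1$ of them. The probability that an exceptional level lies within rescaled distance $a$ of $\tilde E_{\alpha_0}$ is therefore at most
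$$\mathbb P\big(\Xi([-3a,3a])>n_*\big)+(n_*+1)\,o(1).$$
This vanishes when $L\to\infty$ and then $n_*\to\infty$.

Since also $3^{-L}\sup\lambda\to0$, the true spectrum has the same local limit as $\Xi$. Let $E_n$ now denote the ordered levels of $H^{(J)}$, with $n$ uniform. We have shown that, in law,
$$\lambda(E_n)(\delta_n,\dots,\delta_{n+k-1})\longrightarrow(e_1,\dots,e_k). \tag{18}$$

To replace $\lambda$ by $1/\mu_n$, put $\hat\delta_n=\int_{E_n}^{E_{n+1}}\lambda$, with $\hat\delta_n=0$ for $n\ge D$. By (16), these variables have the limit (18). Their means are at most one, because $\int\lambda\le D$. Nonnegative variables that converge in law, with means no larger than the mean of the limit, are uniformly integrable. So for fixed $Q_0$,
$$\limsup_{L\to\infty}\mathbb E\Big|\frac1{Q_0}\sum_{l<Q_0}\hat\delta_{n+l}-1\Big|\le Q_0^{-1/2}.$$
Split $Q$ consecutive gaps into blocks of length $Q_0$, and let $Q_0\to\infty$. This gives $Q^{-1}\int_{E_n}^{E_{n+Q}}\lambda\to1$ in probability. By (1), $Q\ll\epsilon_0D/L^2$, so this interval is shorter than $\epsilon_0$ with high probability. Equation (16) then yields $\lambda(E_n)\mu_n\to1$.

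Finally, let $f_n$ be the summand in (2). For fixed $Q_0$, the variables $f_n,\dots,f_{n+Q_0-1}$ converge jointly to a bounded sequence whose terms are independent at distance $k$ or more. Hence
$$\limsup_{L\to\infty}\mathbb E\Big|\frac1{Q_0}\sum_{l<Q_0}f_{n+l}-\mathbb Ef\Big|\le C\sqrt{k/Q_0}.$$
Averaging these blocks over $aD<n\le bD$ and letting $Q_0\to\infty$ proves (2). ∎

## 5. Discussion

### 5.1 Level dynamics and resonances

Following levels under a random change of the Hamiltonian goes back to Dyson [15]. Serbyn and Moore [16] and Garratt, Roy and Chalker [17] used this picture heuristically for MBL. That independent displacements produce Poisson statistics is a classical result of Dobrushin [18]. Our count of nearly orthogonal tuples follows the proofs for classical spins [6]. The new ingredients are the sequence of matchings that controls non-commuting Hamiltonians down to the level spacing, and the proof in Appendix B that profiles distinguish eigenstates even inside resonant regions.

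Resonances produce a dip in the DOG at small gaps [2, 17], which Ref. [2] observed to narrow with $L$. For the models of Theorems 2 and 3, the limit (4) shows that this dip disappears at every fixed bin width.

### 5.2 The choice of spectral window

Some averaging over the position of the window is necessary in Theorem 1. The spectrum of $\sum_xh_xZ_x$ is symmetric about zero, so a window placed exactly at its centre contains pairs of equal gaps.

Our results concern fixed $N$ as $L\to\infty$. They are consistent with the non-Poisson higher moments of the full-spectrum SFF found for strongly localized circuits [19] and free fermions [20].

## 6. Summary and outlook

We have derived the Poisson forms of the SFF, the DOG and all joint gap distributions from microscopic Hamiltonians. For the chain (7) the result is unconditional but needs polynomially growing disorder. At fixed disorder it holds for the chains (8) under LLA, which remains unproved.

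When only the fields are random, a proof at fixed disorder would need a new argument for (C3), because Appendix B uses the randomness of every coupling. Verifying (C1)–(C3) for the Floquet chain of Ref. [2] is also open. Quasiperiodic chains have too few random parameters for our method.

## Appendix A. The random-field chain

We use Theorem 1 of Ref. [8] in the following form. There are $\gamma_0>0$ and $c\in(0,1]$ with this property. Let $\gamma<\gamma_0$ and
$$H=\sum_x\theta_xZ_x+\sum_I(\gamma/2)^{|I|}W_I,$$
where the $\theta_x$ are independent and uniform on $[0,1]$, and $W_I$ is deterministic, Hermitian and supported in the interval $I$, with $\|W_I\|\le1$. With probability at least $e^{-\gamma^cL}$, there is a unitary $U$ with $U^\dagger HU$ diagonal such that, for every $x$, $UZ_xU^\dagger=\sum_{n\ge0}O_n$. Here $O_n$ is supported within distance $n$ of $x$, and $\|O_n\|\le\gamma^{cn}$.

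Divide (7) by $W$ and add $\frac12\sum_xZ_x$, which vanishes in the sector. The result has the form above with $\gamma=CW^{-1/3}$. It also has the form (5), with the $Z_x$ as the $A_i$.

The operator $\tilde Z_x=UZ_xU^\dagger$ commutes with $H$ and lies within $C\gamma^c$ of the one-site operator $O_0$. Since $[O_0,H]=\theta_x[O_0,Z_x]+O(\gamma)$, we get
$$\theta_x\|[O_0,Z_x]\|\le CL\gamma^c .$$
With probability at least $1-L^{-2}$, all $\theta_x\ge L^{-3}$. Then $O_0$ is diagonal up to an error $CL^4\gamma^c$. Because $\tilde Z_x$ is traceless and squares to one, it follows that $\|\tilde Z_x\mp Z_x\|\le CL^4\gamma^c$ for one choice of sign.

Each $\tilde Z_x$ is diagonal in the eigenbasis, so $\Phi\le CL^9\gamma^{2c}$. For large enough $p$ this is below $L^{-10}$, and the total failure probability is $O(L^{-2})$. The profiles then lie within $1/4$, in each coordinate, of distinct sign vectors. Thus (C1)–(C3) hold with $d=1$ and $q=1/2$, which proves Theorem 2. ∎

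## Appendix B. The chains at fixed disorder

Here $H_0=0$, and the $A_i$ are the $Z_x$ and the nonzero $\gamma^{|I|}W_I$.

### B.1 Regular boxes

We use Theorem 1 and Corollaries 1 and 3 of Ref. [10]. Given $C_0,\nu$, there are $\gamma_0,b,c,C>0$ such that the following holds for every chain (8) obeying (9) with $\gamma<\gamma_0$. There are a random set of sites $\mathcal R$ and a unitary $U$ such that the vectors $\psi_\sigma=U|\sigma\rangle$, labelled by spin configurations, are the eigenstates, and:

1. For $O$ supported in an interval $I$, each of $UOU^\dagger$ and $U^\dagger OU$ is a sum of operators $O_{I'}$ supported in intervals $I'\supset I$, with $\sum_{I'}\gamma^{-c|I'\setminus(I\cup\mathcal R)|}\|O_{I'}\|\le C\|O\|$.
2. For every interval $I$, $\ \mathbb P(|I\cap\mathcal R|\ge|I|/2)\le\gamma^{c|I|^b}$.
3. For $x\notin\mathcal R$ and all $\sigma$, $\ |\langle Z_x\rangle_{\psi_\sigma}-\sigma_x|\le C\gamma^c$.

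We apply this to each $H_B$ as a chain in its own right. Let $r_k=100^kR$ and $n_k=10^4r_k$. Let $B(x,a)$ be the set of sites of the chain within distance $a$ of $x$, and put $B_k(x)=B(x,n_k)$. For a constant $\kappa\ge10$, call $B=B_k(x)$ *regular* if:

- **(a)** All level spacings of $H_B$ are at least $e^{-\kappa n_k}$.
- **(b)** Conjugation by its $U$ or $U^\dagger$ takes any $O$ supported in an interval to within $e^{-500\kappa n_k}\|O\|$ of an operator supported within distance $r_k$ of that interval.
- **(c)** If $k=0$, then $|\langle O\rangle_{\psi_\sigma}-\langle\sigma|O|\sigma\rangle|\le\|O\|/200$ for all $O$ and $\sigma$.

Regularity depends only on the disorder in $B$. Taking $C_0\ge1$, (a) fails with probability at most $C_0^{3n_k}e^{-\nu\kappa n_k}$.

If no interval of length $r_k$ is half covered by $\mathcal R$, property 1 bounds the error in (b) by $C\gamma^{cr_k/2}\|O\|$. So for small $\gamma$, (b) fails with probability at most $3n_k\gamma^{cr_k^b}$.

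If $\mathcal R$ is empty, property 3 gives $1-|\langle\sigma|\psi_\sigma\rangle|^2\le Cn_0\gamma^c$ at level zero. So for small $\gamma$, (c) fails with probability at most $3n_0\gamma^c$. Choosing $\kappa$ large and then $\gamma$ small, we obtain
$$\mathbb P(B_k(x)\text{ is not regular})\le n_k^{-100}\qquad\text{for all }k,x. \tag{B1}$$

### B.2 Comparing boxes

Let $B=B_k(x)$ be regular, and write $n=n_k$, $r=r_k$. Let $B'\supset B$ be an interval, and let $O$ be supported in $B(x,n/2)$ with $\|O\|\le1$. A label $B$ on an evolution or a time average means that it is generated by $H_B$.

Apply (b) to each term of $H_B$ and take diagonal parts. This puts $U^\dagger H_BU$ within $Cne^{-500\kappa n}$ of a sum of commuting operators, each supported on at most $3r$ consecutive sites. Evolution under such a sum enlarges a support by at most $3r$ on each side. Using (b) twice more, $O_B(t)$ lies within $Cn(1+|t|)e^{-500\kappa n}$ of an operator supported in $B(x,n/2+5r)$.

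Only a bounded number of terms of $H_{B'}-H_B$ meet $B$, and none meets this support. Duhamel's formula gives
$$\|O_{B'}(t)-O_B(t)\|\le Cn(1+|t|)^2e^{-500\kappa n}. \tag{B2}$$

For any Hamiltonian on $a$ sites with smallest spacing $g$, the Hilbert–Schmidt norm gives $\|\mathcal A_TO-\mathcal A_\infty O\|\le2^{1+a/2}/(Tg)$. For $T=T_k=e^{200\kappa n_k}$ and a regular box of level $k$ or $k+1$, this is at most $e^{-80\kappa n_k}$. Together with (B2), and for large $\kappa$,
$$\|\mathcal A^{B'}_{T_k}O-\mathcal A^B_\infty O\|\le e^{-20\kappa n_k}. \tag{B3}$$

Now suppose that either $B'$ is a regular box of level $k+1$, or $B'=B_l(x)$ with $B_k(x),\dots,B_l(x)$ all regular. For large $l$, the second case covers the whole chain. Using (B3), summed over levels in the second case, we get
$$\|\mathcal A^{B'}_\infty O-\mathcal A^B_\infty O\|\le3e^{-20\kappa n_k}. \tag{B4}$$

In these cases, for every eigenstate $\psi$ of $H_{B'}$ there is one eigenstate $\phi$ of $H_B$ such that
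$$|\langle O\rangle_\psi-\langle O\rangle_\phi|\le e^{-10\kappa n_k}\qquad\text{for all such }O. \tag{B5}$$
To see this, let $\pi_\phi$ be the probability of outcome $\phi$ when $H_B$ is measured in $\psi$. For a Pauli string $P$ in $B(x,n/2)$, applying (B4) to $\psi$ gives
$$\sum_\phi\pi_\phi\big(\langle P\rangle_\phi-\langle P\rangle_\psi\big)^2\le9e^{-40\kappa n}.$$
Sum over the at most $4^{n+1}$ strings and choose the best $\phi$. The Pauli coefficients of $O$ have square sum at most one, so the Cauchy–Schwarz inequality gives (B5).

### B.3 Profiles distinguish eigenstates

We use a multiscale induction in the manner of Ref. [21]. Put $d_k=e^{-2\kappa n_k}$. Call a regular box $B_k(x)$ *rigid* if the following holds for any two of its eigenstates. If their expectations of all $A_i$ supported in $B(x,n_k/2)$ agree within $d_k$, then their expectations of every $O$ supported in $B(x,n_k/10)$ agree within $\|O\|/10$. By (c), regular boxes of level zero are rigid.

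Let $n=n_{k+1}$ and $r=r_{k+1}=n_k/100$. Suppose that $B_{k+1}(x)$ is regular. Suppose also that on each side where $x\pm n/4$ lies in the chain, there is $y_\pm\in\{x\pm n/5,\ x\pm n/4\}$ with $B_k(y_\pm)$ rigid. On any other side, let $y_\pm$ be the end of the chain. We claim that $B_{k+1}(x)$ is rigid.

Take eigenstates $\psi_\sigma,\psi_{\sigma'}$ of this box whose expectations of the $A_i$ in $B(x,n/2)$ agree within $d_{k+1}$. We have $d_{k+1}+2e^{-10\kappa n_k}\le d_k$. So at each rigid box $B_k(y_\pm)$, (B5) and rigidity show that the two states agree within $\|O\|/5$ on $B(y_\pm,10r)$. Applying this to the local approximation of $UZ_zU^\dagger$ gives $\sigma_z=\sigma'_z$ for $z\in B(y_\pm,5r)$.

Let $\sigma''$ equal $\sigma'$ on $[y_-,y_+]$ and $\sigma$ elsewhere. By (b), each $U^\dagger A_iU$ is approximately supported on an interval of at most $3r$ sites. If that interval meets $[y_-,y_+]$, then $\sigma''=\sigma'$ on it, and $A_i$ is supported in $B(x,n/2)$. Otherwise $\sigma''=\sigma$ on it. In both cases, the expectations of $A_i$ in $\psi_{\sigma''}$ and $\psi_\sigma$ agree within $d_{k+1}+2e^{-500\kappa n}$.

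Every term of the Hamiltonian has the form $h_iA_i$. Therefore
$$|E_{\sigma''}-E_\sigma|\le Cn\,(d_{k+1}+2e^{-500\kappa n})<e^{-\kappa n}.$$
By (a), $\sigma''=\sigma$. Hence $\sigma=\sigma'$ on $[y_-,y_+]\supset B(x,n/5)$, and (b) proves the claim.

The two candidate boxes on each side are disjoint, hence independent. The largest probability $p_k$ that a box of level $k$ is not rigid thus satisfies
$$p_0\le n_0^{-100},\qquad p_{k+1}\le n_{k+1}^{-100}+2p_k^2 .$$
By induction, $p_k\le2n_k^{-100}$.

### B.4 Verifying the criterion

Let $k$ and $l$ be the largest levels with $n_k\le L^{1/10}$ and $n_l\le L^{1/6}$, and put $d=d_k/2$. With probability $1-O(L^{-9})$, all boxes of level $k$ are rigid, all boxes of higher level are regular, and the unitary of the whole chain satisfies (b) with the parameters of level $k$. We work on this event.

**(C1).** By (B3) and (B4), $\|\mathcal A_{T_l}A_i-\mathcal A_\infty A_i\|\le4e^{-20\kappa n_l}$ for the whole chain. Since $\omega T_l\le1$, averaging retains at least half the modulus of each matrix element counted in (6). Hence $\Phi\le CLe^{-40\kappa n_l}\le d^4L^{-10}$.

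**(C2).** If the boxes centred at $x$ are regular at all levels, (c) and (B5) give $|\langle Z_x\rangle|\ge0.99$ in every eigenstate. The event that they are regular at all levels below $k$ has probability at least $0.9$. These events are independent for sites more than $2n_k$ apart. By Chebyshev's inequality, at least $L/2$ of them occur with probability $1-o(1)$. We may take $q=0.4$.

**(C3).** Suppose that $\psi_\sigma$ and $\psi_{\sigma'}$ have profiles closer than $d$. By (B5) and rigidity, they agree within $\|O\|/5$ on every $B(x,n_k/10)$. Testing with the local approximation of $UZ_xU^\dagger$ gives $\sigma_x=\sigma'_x$ for every $x$, so the states coincide.

These estimates hold in operator norm or for all eigenstates. They therefore hold in a conserved sector too, and Theorem 1 applies. ∎

## Appendix C. The mean level spacing

We prove the last assertion of Theorem 3. Let $\mathrm{tr}=2^{-L}\mathrm{Tr}$, $z(t)=\mathrm{tr}\,e^{-itH}$ and $T=e^{L^{0.35}}$. We first show that, in probability,
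$$\sqrt L\int_{-T}^T|z(t)-e^{-vt^2/2}|\,dt\to0 . \tag{C}$$

**Short times.** For a bounded finite-range Hamiltonian, $\log z$ is analytic and $O(L)$ in a fixed complex disc about zero [22]. Hence
$$\log z(t)=-\tfrac12t^2\,\mathrm{tr}H^2+O(L|t|^3).$$
The quantity $\mathrm{tr}H^2$ is a sum of $O(L)$ bounded, finitely dependent terms. It therefore equals $v+O(\sqrt L)$ in probability, and $L/4\le v\le CL$ for small $\gamma$. For a small constant $t_0\le1$, dominated convergence in the variable $t\sqrt L$ handles the range $|t|\le t_0$.

**Long times.** Let $t_0\le t\le T$. Choose a level $k$ with $n_k$ of order $L^{0.4}$, and a set $Y$ of order $L^{0.6}$ sites whose boxes $B_k(x)$ are disjoint. The maps $O\mapsto(O+X_xOX_x)/2$ are commuting orthogonal projections that fix the identity. Applying their product to $e^{-itH}$, and writing $X_S=\prod_{x\in S}X_x$, gives
$$|z(t)|^2\le2^{-|Y|}\sum_{S\subset Y}\mathrm{tr}\,[X_S(t)X_S].$$
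With probability $1-o(1)$ all these boxes are regular. On that event, (B2) gives
$$|z(t)|^2\le\prod_{x\in Y}\Big(1-\tfrac14a_x^2\Big)+e^{-cL^{0.4}},\qquad a_x=\|(X_x)_{B_k(x)}(t)-X_x\|_2 .$$
The $a_x$ are independent. We show that each is bounded below with positive probability.

With probability at least $0.4$, we have $h_x\le1/2$ and the boxes $B_0(x),\dots,B_k(x)$ are regular. Then every eigenstate of $B_k(x)$ has $|\langle Z_x\rangle|\ge0.99$. Under the box evolution it follows that, at all times $t'$,
$$\|Z_x(t')-Z_x\|_2\le2\sqrt{1-0.99^2}<0.3 .$$
Increase $h_x$ by $\theta/t$, where $\theta=t_0/2$. By Duhamel's formula, this multiplies the box propagator on the right by a unitary $\mathcal W$ with $\|\mathcal W-e^{-i\theta Z_x}\|_2\le0.3\theta$. So the old and new values of $a_x$ sum to at least
$$\|\mathcal W^\dagger X_x\mathcal W-X_x\|_2\ge2\sin\theta-0.6\theta\ge\theta .$$
The shift preserves Lebesgue measure and keeps $h_x$ in $[0,1]$. Hence $\mathbb P(a_x\ge\theta/2)\ge0.2$. The mean of $|z(t)|^2$ on the regular event is therefore at most $e^{-cL^{0.4}}$. Integrating over $t$ and using $z(-t)=\overline{z(t)}$ completes the proof of (C).

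**Counting levels.** The indicator of an interval $I$ has a majorant and a minorant that lie within $C/T$ of it in $L^1$ and have Fourier transforms supported in $[-T,T]$ [23]. By (C), the number of levels in $I$ is
$$D\int_Ig_v+o\big(D|I|/\sqrt L\big),$$
uniformly over intervals with $|I|\ge e^{-2L^{1/3}}$. Take $Q=\lfloor De^{-L^{1/3}}\rfloor$ in (1). Then $\mu_n/\bar\mu(E_n)\to1$ in probability, uniformly for $|E_n|\le a\sqrt L$ with $a$ fixed. The remaining levels form a fraction $O(a^{-2})$ of the spectrum, which proves the assertion. ∎

## Appendix D. Floquet chains

Let $\mathcal F=\mathcal F_0e^{-i\sum_xh_xZ_x}$, with $\mathcal F_0$ a fixed unitary, and assume that its spectrum is almost surely simple. The Floquet operator of Ref. [2] is unitarily equivalent to one of this form. Theorem 1 holds for the quasienergies of $\mathcal F$, with distances in (6) measured on the circle. The $h_x$ need not be bounded. The proof requires two changes.

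First, in Lemma 1 take $\mathcal F'=\mathcal Fe^{-i\epsilon V}$ and $V(t)=\mathcal F^{-t}V\mathcal F^t$, and set
$$\mathcal A_TV=\frac1T\sum_{t=0}^{T-1}V(t),\qquad S=-i\sum_{t=0}^{T-1}\Big(1-\frac{t+1}T\Big)V(t).$$
Summation by parts gives $\mathcal F^{-1}S\mathcal F-S=i(V-\mathcal A_TV)$. Therefore
$$e^{\epsilon S}\mathcal F'e^{-\epsilon S}=\mathcal F(1-i\epsilon\mathcal A_TV)+O(\epsilon^2T^2L^2).$$
Here $\epsilon T^2$ is still smaller than any fixed power of $d/L$, and (12) holds with $\pi^2$ in place of 4. We compare with $\mathcal Fe^{-i\epsilon\mathcal A_\infty V}$. The matching argument applies to normal matrices, and chord and arc lengths are comparable, so (11) follows.

Second, cut the circle at a uniformly random point and lift the increments to the real line. The expected number of levels starting within $L^2\epsilon_0$ of the cut is $o(D)$. We count these as exceptional in Section 4.4, and the rest of the proof is unchanged. ∎
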